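\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Undecidability of polyhedral billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a convex polyhedron of $\R^3$ with integer vertices in which the billiard map is Turing complete. No algorithm decides whether the orbit of a rational point, in a fixed rational direction, is periodic, or whether it meets a fixed face.
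\end{abstract}

\section{Introduction}
Let $P$ be a convex polyhedron of $\R^3$. A point travels inside $P$ along straight lines and is reflected by the faces, and the billiard map $T$ sends each impact to the next one. Recording the faces which are hit turns an orbit into an infinite word. B\'edaride \cite{Be} asked how complex these words are. He proved that $T$ has zero topological entropy, as was known for polygons \cite{Ka,GKT,GH}. In this sense polyhedral billiard is never chaotic.

Is it then predictable? If the vertices and the initial condition have rational coordinates, every impact can be computed exactly. Can we tell whether a given letter will ever appear in the word, or whether the orbit is periodic?

This is the ray tracing problem, for plane mirrors. Moore \cite{Moo} showed how parabolic mirrors can simulate a Turing machine. Reif, Tygar and Yoshida \cite{RTY} proved that ray tracing in $\R^3$ with rational data is undecidable when quadratic mirrors or refraction are allowed. For plane mirrors with rational data they obtained PSPACE-hardness. More recently, Turing completeness was proved in the plane, with curved walls by Miranda and Ramos \cite{MR}, and with lenses by Adejoh, Jakoby, Mohanty and Schindelhauer \cite{AJMS}. These undecidability results rely on optical elements which dilate a beam, and so give access to the digits of its position. A plane mirror acts by an isometry and cannot do this. To our knowledge the case of plane mirrors with rational data has remained open, even without convexity.

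We settle it with a single convex polyhedron.

\begin{theorem}\label{main}
There exist a convex polyhedron $P\subset\R^3$ with integer vertices, a face $F$ of $P$, a direction $v\in\Q^3$, and a computable sequence $(m_e)_{e\in\N}$ of rational points of $\partial P$ with the following property. The orbit of $(m_e,v)$ never meets an edge, and these statements are equivalent:

$(i)$ the Turing machine of index $e$ halts on the empty input;

$(ii)$ the forward orbit of $(m_e,v)$ meets $F$;

$(iii)$ the orbit of $(m_e,v)$ is periodic.
\end{theorem}

\begin{corollary}\label{cor}
In this polyhedron no algorithm decides, given a rational point $m$, whether the orbit of $(m,v)$ meets $F$, or whether it is periodic. The periods of the periodic ones among these orbits are not bounded by any computable function of the number of digits of $m$. Such a polyhedron exists in every dimension $d\geq3$.
\end{corollary}

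By \cite{Be} this Turing complete system has zero entropy. We refer to \cite{BCMP} for the relation between the two notions.

\subsection{Overview of the proof}
A thin parallel beam has a transverse coordinate $z\in\C$. A face acts on $z$ by an isometry, and an edge tests on which side of a line $z$ lies. In Section 2 we call a finite network of such operations a circuit.

The difficulty is to store unbounded data in a bounded set with finitely many isometries. The key point is in Section 3. If $z$ is close to the vertex of a triangle, then a rotation of infinite order brings it back to the triangle only after a long time, and the return map is a rotation by an angle $\sigma$ comparable to the distance from $z$ to the vertex. Products of such return maps are exact translations of size $\sigma^2$. They hardly change the distance to the vertex, so they can be repeated about $1/\sigma$ times. Hence one finite circuit provides two counters of arbitrarily large capacity.

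In Section 4 we run a universal machine on these counters. When they overflow we undo the computation, following Bennett \cite{Ben}, and try again at another scale. A second use of Section 3 allows the input to be stored in the initial point. In Section 5 we realize any circuit in a convex polyhedron, by perturbing orbits of the billiard in a ball.

We do not estimate the number of faces of $P$. The method needs two transverse coordinates, and we leave open the case of polygons.

\section{Background and notations}
\subsection{Counter machines}
A two-counter machine has finitely many states, two counters with values in $\N$, and finitely many instructions. An instruction goes from a source state to a target state. It either does nothing, or adds $\pm1$ to a counter, or requires a counter to be zero, or requires it to be nonzero. We call the machine \emph{reversible} if two distinct instructions with the same source, or with the same target, are always the instructions ``zero'' and ``nonzero'' of one counter. Then a configuration has at most one successor and at most one predecessor.

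We use Morita's reversible version of Minsky's theorem.

\begin{theorem}[\cite{Mi,Mor}]\label{morita}
Let $E\subset\N$ be recursively enumerable. There is a reversible two-counter machine, whose initial state is the target of no instruction and whose final state is the source of none, with the following property. Started with the counters $(0,2^N)$, it reaches the final state if $N\in E$, and it runs forever otherwise.
\end{theorem}

\subsection{Circuits}
\begin{definition}
A \emph{circuit} is a finite directed graph whose edges are called wires. Each wire carries an isometry $z\mapsto\gamma z+c$ of $\C$, with $|\gamma|=1$. There are four kinds of vertices.

$\bullet$ An \emph{entrance} has one outgoing wire, and an \emph{exit} has one incoming wire.

$\bullet$ A \emph{fork} has one incoming wire, and two outgoing wires labelled $+$ and $-$.

$\bullet$ A \emph{join} has two incoming wires labelled $+$ and $-$, and one outgoing wire.
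\end{definition}

The sign of $z$ is $+$ if $\im z\geq0$, and $-$ otherwise. A point $z\in\C$ moves through the circuit as follows. Along a wire it is transformed by the isometry. At a fork it takes the wire labelled by its sign. It can cross a join only if it arrives by the wire labelled by its sign. The sequence of its values at the ends of the wires is called a \emph{run}.

A run is determined both forwards and backwards. Reversing the wires of a circuit $\mathsf G$ and inverting their isometries gives a circuit $\mathsf G^{-1}$, whose runs are those of $\mathsf G$ read backwards. We connect an exit to an entrance by concatenating the two wires.

A circuit is \emph{rational} if all the $\gamma$ and $c$ are in $\Q(i)$. In a \emph{family} of circuits, the graph and the $\gamma\in\Q(i)$ are fixed, and the $c$ are affine functions of some parameters, with coefficients in $\Q(i)$.

\subsection{Tests and loops}
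A half-plane is rational if it has the form $\{\im(\gamma z+c)\geq0\}$ with $\gamma,c\in\Q(i)$ and $|\gamma|=1$. The directions of these half-planes are dense. A rational polygon is a finite intersection of rational half-planes. It may be unbounded.

A \emph{test} of a set $W$ is a circuit which leaves $z$ unchanged and sends it to the exit ``yes'' or ``no'' according as $z\in W$ or not. A fork, with suitable isometries on its wires, tests a rational half-plane $H$. To test $H\cap W$, we test $H$ and then $W$, and we merge the two exits ``no'' by a reversed test of $H$. Thus every rational polygon has a rational test.

The \emph{loop} ``repeat $\mathsf G$ until $z\in W$'' consists of a reversed test of some set $W'$, followed by $\mathsf G$, followed by a test of $W$ whose exit ``no'' is connected to the entrance ``no'' of the reversed test. It works provided that the initial point is in $W'$ and the points which are sent back are not. We call $W'$ the entry set. Taking $W'=W$, we get a circuit which computes the first return map of an isometry to a rational polygon $W$.

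\section{Return maps of rotations}
Let $\omega=(3+4i)/5$, which is not a root of unity. Write $\omega^j=e^{i\sigma_j}$ with $\sigma_j\in(-\pi,\pi)$. For $c\in\C$ put $R_c(z)=c+\omega(z-c)$. For bounded $c$ we have
\begin{equation}\label{exp}
R_c^j(z)=z+(e^{i\sigma_j}-1)(z-c)=z-ic\,\sigma_j+O(|z\sigma_j|+\sigma_j^2).
\end{equation}

\begin{definition}
An integer $q\geq1$ is \emph{good} if $\sigma_q>0$ and $\sigma_j\notin[-\sigma_q/2,\,3\sigma_q/2]$ for $0<j<q$. It is a \emph{record} if $\sigma_q>0$ and $|\sigma_j|>\sigma_q$ for $0<j<q$. When $q$ is given we write
$$\sigma=\sigma_q,\qquad s=\sin\sigma,\qquad \tau=1-\cos\sigma.$$
\end{definition}
The numbers $s,\tau$ are rational, and $s\sim\sigma$, $\tau\sim\sigma^2/2$ as $\sigma\to0$.

The errors of the successive best approximations of an irrational number alternate in sign. So there are infinitely many records, and $\sigma\to0$ along them. If $q$ is a record, then
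\begin{equation}\label{rec}
\sigma_j\notin[-\sigma,2\sigma]\quad\text{for }0<j<q.
\end{equation}
Indeed, otherwise $\sigma<\sigma_j\leq2\sigma$, and then $|\sigma_{q-j}|\leq\sigma$. In particular every record is good.

\begin{lemma}\label{sector}
Let $c_0\neq0$, and let $V$ be a closed convex sector with vertex $0$ which meets the line $i\R c_0$ only at $0$. Let $W$ be a small enough triangle, cut from $V$, with vertex $0$. If $c$ is close to $c_0$ and both $z$ and $R_c^j(z)$ are in $W$, then $\sigma_j=O(|z|)$, uniformly in $c,z,j$.
\end{lemma}
\begin{proof}
On $W$ the function $\big||z-c|^2-|c|^2\big|=\big||z|^2-2\re(z\bar c)\big|$ is comparable to $|z|$. It is invariant by $R_c$, hence $R_c^j(z)=O(|z|)$. As $|z-c|$ is bounded below, the first equality of \eqref{exp} gives the result.
\end{proof}

\begin{lemma}\label{rot}
Let $a,b\in\Q(i)$ be linearly independent over $\R$, and let $c_0=i(b-a)$. There exist $r>0$ and a family of circuits $\mathsf R(c)$ with the following property. If $|c-c_0|<r$, and $q$ is good with $\sigma<r$, then $\mathsf R(c)$ acts as $R_c^q$ on the disc $|z-sa|<rs$, and $\mathsf R(c)^{-1}$ acts as $R_c^{-q}$ on the disc $|z-sb|<rs$.
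\end{lemma}
\begin{proof}
Choose a rational sector $V$ with vertex $0$ which meets the line $\{a+t(b-a)\}$ in the segment $t_0\leq t\leq t_1$, where $-1/2<t_0<0$ and $1<t_1<3/2$. Let $W$ be a rational triangle as in Lemma \ref{sector}, and let $\mathsf R(c)$ compute the first return map of $R_c$ to $W$.

Let $r$ be small and $|z-sa|<rs$, so that $z\in W$. If $t=\sigma_j/\sigma$ is bounded, then \eqref{exp} gives
$$R_c^j(z)/s=a+t(b-a)+O(r).$$
For $j=q$ this shows that $R_c^q(z)\in W$. Conversely suppose $R_c^j(z)\in W$ with $j>0$. Then $t$ is bounded by Lemma \ref{sector}, so the formula forces $t\in[-1/2,3/2]$. Since $q$ is good we get $j\geq q$. Thus the return time is $q$.

The statement on the inverse follows after decreasing $r$, because $R_c^{-q}(z)/s$ is close to $a$ when $z/s$ is close to $b$.
\end{proof}

The next result gives the small translations. It rests on the classical fact that a commutator of isometries close to the identity is of second order.

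\begin{proposition}\label{trans}
Let $a,x_0,y_0\in\Q(i)$ with $a\neq0$ and $a+x_0\neq0$. There exist $r>0$ and a family of circuits $\mathsf S(x,y)$ with the following property. If $|x-x_0|<r$, $|y-y_0|<r$, and $q$ is good with $\sigma<r$, then $\mathsf S(x,y)$ acts on the disc $|z-sa|<rs$ as
$$z\longmapsto z+sx+\tau y.$$
These runs stay in a bounded set which does not depend on $q,x,y$.
\end{proposition}
\begin{proof}
Let $u=\omega^q$. As $R_c^q(z)=uz+(1-u)c$, we have
$$R_c^qR_{c'}^{-q}(z)=z+(1-u)(c-c'),\qquad R_{c'}^{-q}R_c^q(z)=z+(1-\bar u)(c'-c).$$
Let $a,b\in\Q(i)$ be nonzero, and choose $m\in\Q(i)$ outside $\R a\cup\R b$. Apply Lemma \ref{rot} to the pairs $(m,a)$ and $(m,b)$. The first identity then gives a family of circuits which translates the points near $sa$ by $(1-u)d$, for $d$ close to $i(b-a)$. In the same way the pairs $(a,m)$ and $(b,m)$, with the second identity, give the translation by $(1-\bar u)d'$, for $d'$ close to $-i(b-a)$. In both cases the image is near $sb$. Here, and whenever we compose such circuits, we decrease $r$ so that each image lies in the next disc.

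Now $1-u=\tau-is$, hence
$$sx+\tau y=(1-u)\,\frac{y+ix}2+(1-\bar u)\,\frac{y-ix}2.$$
So we compose two of these circuits. The intermediate value of $z/s$ is close to $a+(x_0-iy_0)/2$, and we are done if this number is not zero. Otherwise we translate first by $sx_1+\tau y$ and then by $s(x-x_1)$, for a fixed $x_1\in\Q(i)$. All the intermediate values are nonzero, except for finitely many $x_1$.

In each loop the point stays on a circle with bounded centre which meets a fixed triangle. This gives the last statement.
\end{proof}

\section{A universal circuit}
Fix a computable sequence of records $(q_k)$ such that the corresponding numbers $\beta_k=\tau/s$ satisfy
$$0<\beta_k<\frac14,\qquad \frac1{4\beta_{k+1}}>\frac1{4\beta_k}+2.$$
Fix a computable map $k\mapsto e(k)$ which takes every value of $\N$ infinitely often. We say that $k$ \emph{halts} if the Turing machine of index $e(k)$ halts on the empty input. The set
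$$E=\Big\{N\in\N:\ \Big|N-\frac1{4\beta_k}\Big|<1\text{ for some $k$ which halts}\Big\}$$
is recursively enumerable. If $|N-1/(4\beta_k)|<1$, then $N\in E$ if and only if $k$ halts.

\subsection{Unbounded counters}
We write $w=\xi+i\eta$, and $Q_\beta=\{0\leq\xi<\beta,\ 3/4\leq\eta<5/4\}$.

\begin{lemma}\label{count}
There is a family of circuits $\mathsf A_\beta$, with a marked entrance and an exit ``halt'', such that for $\beta=\beta_k$:

$(i)$ a point outside $Q_\beta$ leaves by an exit other than ``halt'';

$(ii)$ if $k$ halts, all the points of $Q_\beta$ leave by ``halt'', and their runs stay in a bounded set, which depends on $k$;

$(iii)$ if $k$ does not halt, every point of $Q_\beta$ has an infinite and unbounded run.
\end{lemma}
\begin{proof}
We begin with four tests of half-planes, which reject the points outside $Q_\beta$. We read the two counters $(n_1,n_2)$ as the integers nearest to $\xi$ and $\eta$. Their initial value is $(0,1)$. The conditions $n_1=0$ and $n_2=0$ are the half-planes $\xi<1/2$ and $\eta<1/2$.

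The following two loops send $(0,n)$ to $(0,2n)$ for $n\geq1$:

$\bullet$ repeat $w\mapsto w+2-i$ until $n_2=0$, with entry set $\{n_1=0\}$;

$\bullet$ repeat $w\mapsto w-1+i$ until $n_1=0$, with entry set $\{n_2=0\}$.

Next we repeat ``double $n_2$, then add $\beta$ to $w$'' until $\xi\geq1/4$, with entry set $\{\xi<\beta\}$. The fractional part of $\xi$ stays below $1/4+\beta<1/2$, so it does not disturb the counters. The number $N$ of repetitions satisfies $|N-1/(4\beta)|<1$, and the counters end at $(0,2^N)$.

Finally we run the machine given by Theorem \ref{morita} for the set $E$. Each instruction becomes a wire carrying a translation by $0$, $\pm1$ or $\pm i$. A state which is the source of two instructions becomes a test, and a state which is the target of two instructions becomes a reversed test. The final state is the exit ``halt''.

This gives $(ii)$, since $N$ takes at most two values. In case $(iii)$ the machine runs forever. It never repeats a configuration, because it is reversible and the initial configuration has no predecessor. So the counters are unbounded.
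\end{proof}

\subsection{Key point}
Let $\Gamma$ be the circle $|z-i|=1$. It is tangent to the real axis at $0$, and for each $q$ it contains the point $i-i\omega^q=s+i\tau$.

\begin{lemma}\label{trial}
There exist constants $M,k_0$ and a family of circuits $\mathsf B_\beta$, with a marked entrance and an exit ``halt'', such that for $\beta=\beta_k$ and $k\geq k_0$:

$(i)$ every point of $\Gamma\setminus\{0\}$ leaves by some exit, and its run stays in $|z|\leq M$;

$(ii)$ if $k$ does not halt, none of these points leaves by ``halt'';

$(iii)$ if $k$ halts, all the points of some open arc of $\Gamma$ leave by ``halt''.
\end{lemma}
\begin{proof}
The circuit first checks that $z$ determines a good integer $q$. Then it runs $\mathsf A_\beta$ in the coordinate $w$ defined by
$$z=s+\tau w=s(1+\zeta),\qquad \zeta=(\tau/s)\,w.$$
We describe the second part first.

\emph{Simulation.} The points $z$ and $w$ have the same sign, so we keep the forks and joins of $\mathsf A_\beta$. We replace a wire $w\mapsto\gamma w+c+\beta c'$ by the rotation $z\mapsto\gamma z$, followed by the circuit $\mathsf S(1-\gamma,\,c+\beta c')$ of Proposition \ref{trans} with $a=\gamma$, $x_0=1-\gamma$, $y_0=c$. This has the required effect, since
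$$\gamma z+s(1-\gamma)+\tau(c+\beta c')=s+\tau(\gamma w+c+\beta c').$$
We also use $\mathsf S(i-1,0)$ with $a=1$. Let $r$ be the smallest of the radii of these circuits. Choose $k_0$ so that $|\beta_kc'|<r$ for all the wires and all $k\geq k_0$. Then all these circuits act as stated when $q$ is good, $\sigma<r$ and $|\zeta|<r$.

Fix $0<\varepsilon<\min(r/10,1/20)$ such that the sector $|\im z|\leq\varepsilon\re z$ is rational. Before each simulated wire we insert a \emph{guard}. It tests this sector, applies $\mathsf S(i-1,0)$, tests the sector $|\re z|\leq\varepsilon\im z$, and applies $\mathsf S(i-1,0)^{-1}$. Each answer ``no'' is a new exit. A point with $|\zeta|\leq4\varepsilon$ passes the guard, unchanged, if and only if
$$|\im\zeta|\leq\varepsilon(1+\re\zeta)\quad\text{and}\quad|\re\zeta|\leq\varepsilon(1+\im\zeta).$$
These inequalities imply $|\zeta|\leq3\varepsilon$, and they hold if $|\zeta|\leq\varepsilon/2$.

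A wire changes $|w|$ by a bounded amount, hence $|\zeta|$ by $O(\sigma)$. Suppose that $q$ is good, that $\sigma$ is small, and that $|\zeta|\leq4\varepsilon$ at the start. Then $|\zeta|\leq4\varepsilon$ before every guard. The circuit therefore follows the run of $w$ in $\mathsf A_\beta$ exactly, until this run ends or a guard rejects the point. By Lemma \ref{count} one of these two events occurs.

\emph{Check.} Let $V$ be the rational sector of the points of $\{\re z>0\}$ with slope in $[-3/4,15/8]$, together with $0$. Let $W$ be a rational triangle given by Lemma \ref{sector} for $V$ and $c_0=-1$. Let $V'$ be a rational sector whose slopes form a neighbourhood of $1$ contained in $[1-\varepsilon,1+\varepsilon]$. Let $t_0>0$ be rational and small. Before the simulation we put four operations:

$\bullet$ test that $|\im z|\leq\varepsilon\re z$ and $\re z\leq t_0$;

$\bullet$ apply the first return map of $R_{-1}$ to $W$;

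$\bullet$ test $V'$;

$\bullet$ apply the inverse of the first return map.

Again each answer ``no'' is a new exit. This completes the definition of $\mathsf B_\beta$.

A point $z\in\Gamma\setminus\{0\}$ which passes the first test has the form $z=t+O(t^2)$ with $0<t\leq t_0$. It is interior to $W$, so it returns to $W$. Call $q$ the return time. By Lemma \ref{sector} we have $\sigma_q=O(t)$. By \eqref{exp}, if $\sigma_j=O(t)$, then $R_{-1}^j(z)$ has modulus $O(t)$, positive real part, and slope $\sigma_j/t+O(t)$.

Suppose that the point also passes the test of $V'$. Then $|\sigma_q/t-1|\leq2\varepsilon$. Thus every $j$ with $\sigma_j\in[-\sigma_q/2,3\sigma_q/2]$ satisfies $R_{-1}^j(z)\in W$, and $q$ is good. Moreover $\sigma\leq2t_0$ and $|z-s|\leq3\varepsilon s$. For $t_0$ small enough the simulation is therefore exact. This proves $(ii)$, and $(i)$ as well, the bound coming from Proposition \ref{trans}.

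Now suppose that $k$ halts, and let $q$ be a large record. The circle $\Gamma$ passes through the point $w=i$ with an almost horizontal tangent, so it contains an open arc on which $w\in Q_\beta$. On this arc $t/\sigma\to1$ as $q\to\infty$. Since $[-3/4,15/8]\subset(-1,2)$, property \eqref{rec} shows that the return time to $W$ is exactly $q$. The slope of the return point tends to $1$, so the check succeeds. The runs of $\mathsf A_\beta$ from $Q_\beta$ are bounded independently of $q$, and $\tau/s\to0$. Hence for large $q$ no guard rejects these points, and they leave by ``halt''.
\end{proof}

\subsection{Removing the parameter}
\begin{proposition}\label{univ}
There exist a rational circuit $\mathsf U$, a wire and an exit $f$ of $\mathsf U$, and a computable sequence $z_e\in\Q(i)$ with the following properties. Consider the maximal run, forwards and backwards, which has the value $z_e$ at the beginning of this wire.

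$(i)$ It stays in a bounded set independent of $e$, and it never takes a real value.

$(ii)$ If the machine of index $e$ halts, the run goes from an entrance to the exit $f$.

$(iii)$ Otherwise it is infinite in both directions, and it takes infinitely many values.
\end{proposition}
\begin{proof}
Take $\mathsf B_\beta$ and a copy of $\mathsf B_\beta^{-1}$. Connect every exit of $\mathsf B_\beta$ other than ``halt'' to the corresponding entrance of $\mathsf B_\beta^{-1}$. Connect the marked exit of $\mathsf B_\beta^{-1}$ to the marked entrance of $\mathsf B_\beta$ through the rotation $R_i$. Call this family $\mathsf C_\beta$, and denote its coordinate by $w$.

Let $\beta=\beta_k$ with $k\geq k_0$. Start just before the rotation $R_i$, at a point $w_0=i-i\chi$, where $|\chi|=1$ and $\chi$ is not a power of $\omega$. The points $w_n=R_i^n(w_0)$ are distinct and lie in $\Gamma\setminus\{0\}$. Each of the two half-orbits is dense in $\Gamma$.

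A point which leaves $\mathsf B_\beta$ by an exit other than ``halt'' is restored by $\mathsf B_\beta^{-1}$. So the forward run submits $w_1,w_2,\dots$ to $\mathsf B_\beta$, and stops only if one of them leaves by ``halt''. Symmetrically the backward run submits $w_0,w_{-1},\dots$ to the second copy. By Lemma \ref{trial}, if $k$ halts the run goes from the entrance ``halt'' of the second copy to the exit ``halt'' of the first. Otherwise it is infinite in both directions and visits all the $w_n$. In both cases it stays in a disc $|w|\leq M'$ which does not depend on $k$.

We now use Proposition \ref{trans} a second time, with the record $q=q_k$, for which $\beta_k=\tau/s$. Let $\lambda>0$ be a small rational number, and put
$$z=s(1+\lambda w).$$
Keep the vertices of $\mathsf C_\beta$. Replace each wire $w\mapsto\gamma w+c+\beta c'$ by $z\mapsto\gamma z$, followed by $\mathsf S(1-\gamma+\lambda c,\ \lambda c')$ with $a=\gamma$, $x_0=1-\gamma$, $y_0=0$. The resulting circuit $\mathsf U$ is rational and has no parameter. We have
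$$\gamma z+s(1-\gamma+\lambda c)+\tau\lambda c'=s\big(1+\lambda(\gamma w+c+\beta_kc')\big).$$
The radii in Proposition \ref{trans} do not depend on $\lambda$. Fix $\lambda$ such that $\lambda M'$ and all the $|\lambda c|,|\lambda c'|$ are smaller than these radii. Then, for all $k$ larger than some $k_1\geq k_0$, the circuit $\mathsf U$ reproduces the above run of $\mathsf C_{\beta_k}$, and stays in a fixed bounded set.

Given $e$, take the first $k>k_1$ with $e(k)=e$. It remains to choose $\chi$. Take the first prime $p\equiv1\pmod4$, $p>5$, which divides no denominator of the coefficients of $\mathsf U$, and no numerator or denominator of $s$ and $\lambda$. Write $p=\varpi\bar\varpi$ in $\mathbb Z[i]$. Put $\chi=\bar\varpi/\varpi$, which is not a power of $\omega$, and start at $s(1+\lambda w_0)$.

Let $\mathcal O$ be the ring of the elements of $\Q(i)$ with denominator prime to $p$. Every $\gamma$ of $\mathsf U$ is a unit of $\mathcal O$, since $\gamma\bar\gamma=1$. Hence every value of the run has the form $z=A\chi+B$, with $A\in\mathcal O^\times$ and $B\in\mathcal O$. The $\varpi$-adic valuation of $z$ is $-1$, and that of $\bar z$ is nonnegative. So $z$ is not real. We let $z_e$ be the value of the run at the beginning of the wire on which we started.
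\end{proof}

\begin{remark}
A circuit restricted to a bounded set is an injective planar piecewise isometry. So the reachability problem is undecidable for one such map with rational coefficients, although these maps have zero entropy \cite{Bu}.
\end{remark}

\section{From circuits to convex polyhedra}
\subsection{Definitions}
Fix a rational circuit. A \emph{skeleton} consists of one point of $\R^3$ for each vertex, and of a broken line $p_0,\dots,p_\ell$ for each wire, joining the points of its two ends. Apart from these shared ends all the points are distinct. We attach to each point one or two half-spaces, which have this point on their boundary.

$\bullet$ At $p_j$, $0<j<\ell$, the inner normal $n_j$ is the sum of the unit vectors pointing to $p_{j-1}$ and $p_{j+1}$. We denote by $\rho_j$ the linear reflection in $n_j^\perp$.

$\bullet$ At an entrance or an exit, the inner normal is the unit vector $v_0$ pointing along the wire.

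$\bullet$ At a fork or a join, let $v_+\neq v_-$ be the unit vectors pointing along the labelled wires, and $v_0$ the one pointing along the third wire. There are two half-spaces, with inner normals $v_0+v_\pm$. The corresponding reflections $\rho_\pm$ send $-v_0$ to $v_\pm$.

The skeleton is \emph{convex} if each half-space contains all the other points of the skeleton in its interior.

At a fork or a join $p$, let
$$\Pi(v)=\frac{v-(v\cdot v_0)v_0}{1+v\cdot v_0}$$
be the stereographic projection onto $v_0^\perp$. For $y\perp v_0$, the line $p+y+tv_0$ meets the two boundary planes at $t=-y\cdot\Pi(v_\pm)$. Therefore
\begin{equation}\label{edge}
\text{a ray with direction $-v_0$ hits the plane $+$ first}\iff y\cdot\big(\Pi(v_-)-\Pi(v_+)\big)>0.
\end{equation}
Let $\iota_0:\C\to v_0^\perp$ be the linear isometry such that $\iota_0(i)$ is a positive multiple of $\Pi(v_-)-\Pi(v_+)$ and the basis $(\iota_0(1),\iota_0(i),-v_0)$ is direct. Put $\iota_\pm=\rho_\pm\iota_0$. At an entrance or an exit, we choose any $\iota_0$ with this orientation.

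Each wire now has frames $\iota,\iota'$ at its beginning and at its end. The skeleton is \emph{tuned} if, for every wire $z\mapsto\gamma z+c$,
\begin{equation}\label{tuned}
\rho_{\ell-1}\cdots\rho_1\,\iota(z)=\iota'(\gamma z)\qquad(z\in\C).
\end{equation}
Let $t_j$ be the orthogonal projection of $\rho_{\ell-1}\cdots\rho_{j+1}n_j$ on the plane $\iota'(\C)$. The skeleton is \emph{nondegenerate} if, on every wire, $\rho_1\neq\rho_2$, the segments span $\R^3$, and the $t_j$ span $\iota'(\C)$.

\subsection{Construction of a skeleton}
\begin{lemma}\label{skel}
Every circuit has a convex, tuned, nondegenerate skeleton.
\end{lemma}
\begin{proof}
\emph{Step 1: a drawing on the unit sphere.} Place the vertices on the sphere, and draw each wire as a spherical broken line $p,x_1,x_2,p'$, all the points being in general position. All our arcs are shorter than $\pi$. At a fork or a join $p$, let $e_\pm$ be the unit tangent vectors of the labelled wires, pointing away from $p$. Let $\iota_p:\C\to p^\perp$ be the direct isometry which sends $i$ to a positive multiple of $e_+-e_-$. At an entrance or an exit let $\iota_p$ be any direct isometry.

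Read in these frames, the parallel transport along a wire is a rotation of $\C$. We call \emph{defect} the angle between this rotation and $\gamma$. The transport around a spherical triangle is the rotation by its area. So we can cancel the defect by inserting a triangular loop at $x_1$. We choose the loops so that the great circle of each first arc $[p,x_1]$ contains no other arc.

Each first arc then contains a subarc $[x,x']$ which meets no other arc, and no antipode of an arc. Make $x$, $x'$ and the midpoint $y$ of $[x,x']$ new corners of the wire. Let $y$ move on a short segment $I$ which crosses $[x,x']$ perpendicularly. The defect changes by the signed area of the triangle $xyx'$, so it has opposite signs at the two ends of $I$. We take $I$ so short that the lengths of the two arcs at $y$ vary by less than five per cent, and that these arcs meet the other arcs only at common endpoints and avoid their antipodes.

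These properties survive a small perturbation of the vertices and of the corners other than $y$. A generic perturbation separates the repeated corners, and also gives the following.
\begin{quote}
$(*)$ If $\alpha\neq\alpha'$ are two arcs, every point of $\alpha\cap(\pm\alpha')$ which is not a common endpoint divides $\alpha$ in an irrational ratio.
\end{quote}

\emph{Step 2: convexity.} Let $\delta$ be small. Divide each arc into an even number of equal parts, of length $\delta(1+o(1))$. For the arcs at $y$ we choose these numbers when $y$ is the middle of $I$, and we keep them as $y$ moves. All the parts then have length between $0.9\,\delta$ and $1.1\,\delta$. If $y_0,\dots,y_\ell$ are the division points along a wire, we put
$$p_j=(-1)^jy_j.$$
Thus $p_j=y_j$ at the corners and the vertices. By $(*)$ the points obtained are distinct.

Inside an arc, the $p_j$ are the impacts of an orbit of the billiard in the unit ball. Their half-spaces are tangent to the sphere, so they contain all its other points in their interior.

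Let $p$ be a corner or a vertex. The segments issued from $p$ make an angle at most $0.55\,\delta$ with $-p$, hence so do the inner normals at $p$. The half-spaces at $p$ therefore contain in their interior every point of the sphere at angular distance more than $1.1\,\delta$ from $p$. On the arcs ending at $p$, the other points of even index are at distance at least $1.8\,\delta$ from $p$. By $(*)$, all the remaining points are at a distance bounded below independently of $\delta$. So the skeleton is convex for small $\delta$.

\emph{Step 3: tuning.} At a fork or a join we have $v_\pm=-p-\frac\delta2e_\pm+o(\delta)$ and $v_0=-p+O(\delta)$. Hence
$$\Pi(v_-)-\Pi(v_+)=\tfrac\delta4(e_+-e_-)+o(\delta),$$
and the three frames $\iota_0,\iota_\pm$ tend to $\iota_p$ as $\delta\to0$. At an entrance or an exit we choose $\iota_0$ tending to $\iota_p$. These frames do not depend on the positions of the points $y$.

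Consider an arc with division points $y_a,\dots,y_b$. Since $b-a$ is even, the product of the reflections in $y_{a+1}^\perp,\dots,y_b^\perp$ is the rotation along the arc which sends $y_a$ to $y_b$. On $y_a^\perp$ it is the parallel transport. The true reflections differ from these ones only at the corners, and by $O(\delta)$. The last reflection of the wire, which is absent from \eqref{tuned}, acts trivially on $p'^\perp$.

It follows that $\iota'^{-1}\rho_{\ell-1}\cdots\rho_1\iota$ tends to the parallel transport read in the frames, uniformly in $y\in I$. For small $\delta$ it is thus a rotation, continuous in $y$, and its angle with $\gamma$ changes sign along $I$. The intermediate value theorem gives \eqref{tuned}, independently for each wire.

\emph{Step 4: nondegeneracy.} Clearly $\rho_1\neq\rho_2$. The two arcs at the corner $x_2=p_h$ lie in different planes, so the segments span $\R^3$. The vectors $t_{h-1}$ and $t_{h+1}$ are the images by $\rho_{\ell-1}\cdots\rho_{h+1}$ of two nonzero vectors whose directions tend to the tangent lines of these two arcs at $x_2$. So they are independent for small $\delta$.
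\end{proof}

\begin{lemma}\label{ratskel}
For a rational circuit the skeleton can be chosen so that its points, the unit vectors of its segments and its frames are rational.
\end{lemma}
\begin{proof}
Convexity and nondegeneracy are open conditions. So it suffices to approximate the skeleton of Lemma \ref{skel} by tuned rational ones.

At each vertex, approximate $p$ by a rational point and $(\iota_0(1),\iota_0(i),-v_0)$ by a matrix of $SO_3(\Q)$. At a fork or a join, approximate $\Pi(v_\pm)$ by rational vectors of the new plane $v_0^\perp$ whose difference is parallel to the new $\iota_0(i)$. This defines rational unit vectors $v_\pm$, and rational frames $\iota_\pm$.

Consider a wire. The product $\rho_{\ell-1}\cdots\rho_1$ must satisfy \eqref{tuned} and send the first direction to the last one. These conditions prescribe a rational orthogonal matrix, close to the old product. Approximate $\rho_3,\dots,\rho_{\ell-1}$ by rational reflections. Then $\rho_2\rho_1$ must be a prescribed rational rotation $G$, close to the old one, which is not the identity. The axis of $G$ is rational and close to the old axis. Choose a rational reflection $\rho_1$, close to the old one, whose plane contains this axis. Then $\rho_2=G\rho_1$ is also a rational reflection, close to the old one.

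These reflections determine rational unit directions $d_0,\dots,d_{\ell-1}$ for the segments. As they span $\R^3$, the linear equation $\sum l_jd_j=p'-p$ has rational solutions $(l_j)$ close to the old lengths. This defines the points $p_j$.
\end{proof}

\subsection{The polyhedron}
\begin{proposition}\label{real}
Consider a rational circuit and $M>0$. There is a convex polyhedron with rational vertices with the following properties. To the values $|z|\leq M$ at the beginning of each wire correspond parallel oriented lines with a rational direction, by an injective rational affine map. Every run which stays in $|z|\leq M$ and takes no real value is followed by a billiard orbit which meets no edge. Each entrance and each exit has its own face. The piece of orbit which follows the run meets this face exactly when the run begins or ends there, and then it is perpendicular to the face.
\end{proposition}
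\begin{proof}
Take the skeleton of Lemma \ref{ratskel} and a small rational $\kappa>0$. At an end $p$ of a wire, with frame $\iota$, we represent $z$ by the line through $p+\kappa\iota(z)$ parallel to the adjacent segment.

Translate the half-space at $p_j$ by $\kappa h_jn_j$. By \eqref{tuned}, the successive reflections in the boundary planes along a wire send the line of $z$ to the line through
$$p'+\kappa\Big(\iota'(\gamma z)+2\sum_jh_jt_j\Big)$$
parallel to the last segment. By nondegeneracy we can choose rational numbers $h_j$, independent of $\kappa$, such that $2\sum h_jt_j=\iota'(c)$. The image is then the line of $\gamma z+c$.

Let $P$ be the intersection of all these half-spaces with a large rational cube. For $|z|\leq M$ the lines considered stay within $O(\kappa)$ of the segments of the skeleton. The skeleton is convex. So for small $\kappa$, near each of its points, $P$ coincides with the one or two half-spaces attached to that point, and away from these points the segments stay at a definite distance from $\partial P$. Consequently the lines form a billiard orbit along each wire, and hit the interiors of the intended faces.

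At a fork, \eqref{edge} shows that the ray hits the interior of the face $+$ if $\im z>0$, and of the face $-$ if $\im z<0$. It leaves in the direction $v_\pm$, which points into both half-spaces by convexity. It has the same coordinate $z$ afterwards, because $\iota_\pm=\rho_\pm\iota_0$. The passage through a join is the same passage with time reversed. At an entrance or an exit the ray is parallel to the normal $v_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}
Apply Proposition \ref{real} to the circuit $\mathsf U$ of Proposition \ref{univ}, with a bound $M$ for its runs. After a dilation, the polyhedron $P$ has integer vertices. Let $F$ be the face of the exit $f$. Let $m_e$ be the point where the line of $z_e$ hits the first face of its wire, and let $v$ be the reflected direction. The vector $v$ is rational and independent of $e$. The point $m_e$ is rational and computable from $e$. Since the run takes no real value, the orbit of $(m_e,v)$ follows it without meeting an edge.

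Suppose that the machine of index $e$ halts. The run goes from an entrance to $f$. So the orbit hits a face perpendicularly in the past, and it hits $F$ perpendicularly in the future. After a perpendicular impact an orbit retraces its path. Hence the orbit goes back and forth between these two impacts, and it is periodic.

Suppose that the machine does not halt. The run is infinite in both directions, so the orbit never meets $F$. The run takes infinitely many values, so the orbit uses infinitely many lines, and it is not periodic. This proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
An algorithm for either question, applied to the points $m_e$, would solve the halting problem. The impacts of a rational orbit can be computed exactly, so a computable bound on the periods would give such an algorithm. In dimension $d>3$ take the polyhedron $P\times[0,2]^{d-3}$, the points $(m_e,1,\dots,1)$ and the direction $(v,0,\dots,0)$.
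\end{proof}

\end{document}
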